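\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\In}{\mathcal I}
\newcommand{\Out}{\mathcal O}
\newcommand{\sv}{\mathsf v}
\newcommand{\sa}{\mathsf a}
\newcommand{\Ot}{\widetilde O}
\newcommand{\Nb}{\overline N}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dive}{div}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
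\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Non-uniqueness for weakly stable boundary value problems]{Non-uniqueness of classical solutions to weakly stable quasilinear boundary value problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that classical solutions to weakly stable quasilinear hyperbolic boundary value problems need not be unique, and we find the exponent at which uniqueness is lost. For a problem of the WR class with a nondegenerate three-wave interaction, and for every $r<2$, there are arbitrarily small data with two distinct solutions of class $C^r$. Small solutions of class $C^r$ are unique when $r>2$. The second solution is created by an infinite cascade of resonances and boundary amplifications. For the Euler equations of an ideal gas with a weakly stable outflow condition, no source term is needed: a uniform flow carrying a $C^r$ entropy pattern may spontaneously start to emit sound. With source terms, non-uniqueness also holds, at every subsonic Mach number, for the inflow problem of isentropic gas dynamics considered by Kilque.
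\end{abstract}

\maketitle
\tableofcontents

A $C^1$ solution to a symmetric hyperbolic system is determined by its data. This remains true in a half-space when the boundary condition is dissipative or satisfies the uniform Kreiss--Lopatinskii condition, see \cite{Kre70,Met01,BS07}. The subject of this article is the other structurally stable class of well-posed boundary value problems, the WR class of \cite{BRSZ02}, in which the Lopatinskii determinant has simple roots in the hyperbolic region. We show that in this class the statement is false, even for solutions of class $C^{1,\alpha}$ with $\alpha$ arbitrarily close to $1$.

Problems of this type arise for shock fronts and supersonic vortex sheets. They satisfy energy estimates with the loss of one derivative \cite{Cou04,Cou05,Cor23}, which lead to smooth solutions through a Nash--Moser scheme \cite{CS08}. The estimates of \cite{Cou04} use two derivatives of the coefficients, where uniformly stable problems need only one. The loss reflects the amplification of oscillating waves at the boundary, found in \cite{MR83,AM87} and justified for linear problems in \cite{CG10}. Coulombel and Williams \cite{CW17} built approximate solutions in the corresponding quasilinear regime, where solutions are bounded in $C^1$ and no better, and they left open the question of their stability. Williams \cite{Wil19} proved that resonances produce a double amplification in a linear problem with an oscillating coefficient, and indicated that amplification of any order should occur. Kilque \cite{Kil22} proposed a loop of resonances and amplifications through which a small perturbation climbs to the leading order. He proved this instability for simplified models of the profile equations, and found that his configuration of frequencies does not occur in an example from gas dynamics.

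We work with the exact quasilinear equations and carry the idea of repeated amplification to its end: a perturbation which is \emph{zero} initially becomes nonzero. There are three results.
\begin{itemize}
\item For every $r<2$, solutions of class $C^r$ are not unique (Theorem \ref{th:main}). No arithmetic condition on the frequencies is required, and the example of \cite{Kil22} is covered at every subsonic Mach number (Theorem \ref{th:inflow}).
\item For every $r>2$, small solutions of class $C^r$ are unique (Theorem \ref{th:uniq}).
\item For the Euler equations with a weakly stable subsonic outflow condition, non-uniqueness in $C^r$, $r<2$, occurs with no source term, either in the interior or on the boundary (Theorem \ref{th:outflow}).
\end{itemize}
The solutions of the compressible Euler equations obtained by convex integration in \cite{DS10,CDK15} are weak solutions. Ours are continuously differentiable, so that no entropy inequality can tell them apart. We do not treat the endpoint $r=2$ or free boundaries, and we do not know whether the source terms can be removed in the inflow example.

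The mechanism is as follows. A boundary wave of frequency $N$ radiates an incoming wave. This wave meets a background oscillation of amplitude $\sa$ and resonantly creates an outgoing wave, with a factor $\sa N$. On its return the outgoing wave is amplified by a further factor $N$. The gain $\sa N^2$ can be a positive power of $N$ while the background stays small in $C^r$, $r<2$. A \emph{stage} of the construction first transfers the perturbation to a much lower frequency, at a fixed polynomial cost, and then repeats the loop many times. The stages accumulate at $t=0$. Such concatenations go back to the counterexamples of \cite{Pli63,CJS87}, and the use of an instability to produce non-uniqueness is the principle of \cite{Vis18,ABC22}. The difficulty here is that the energy estimate only gives bounds that are exponential in a power of $N$, against a polynomial gain. We therefore do not prescribe the perturbation in advance. At each stage we choose the background according to the perturbation that is actually present, and we increase it until the exact solution reaches a prescribed size.

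Section \ref{s:not} contains the assumptions and the general statements. In Section \ref{s:energy} we prove an energy estimate for a class of pseudodifferential coefficients and deduce the uniqueness theorem. Section \ref{s:back} describes the background and controls the high frequencies. The amplification and the non-uniqueness theorem are proved in Section \ref{s:inst}. Section \ref{s:gas} deals with gas dynamics.

We write $X\lesssim Y$ when $X\le CY$ for a constant $C$, and $X\sim Y$ when $X\lesssim Y\lesssim X$.

\section{Notation and assumptions}\label{s:not}

\subsection{Position of the problem}

Let $\Omega:=\R\times\T\times\R_+$, with variable $z=(t,y,x)$, and $\Omega_T:=\Omega\cap\{t\le T\}$. The torus $\T=\R/2\pi\mathbb Z$ carries its normalized measure. We set $z':=(t,y)$ and $\partial':=(\partial_t,\partial_y)$. The problem is
\begin{equation}\label{eq:main}
\begin{cases}
L(u,\partial)u:=\partial_tu+A_1(u)\partial_yu+A_2(u)\partial_xu=f,\\
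Bu_{|x=0}=g.
\end{cases}
\end{equation}
The real square matrices $A_1,A_2$ are smooth near $u=0$, and $B$ is a constant real matrix. We put $L_0:=L(0,\partial)$ and, for $\alpha=(\tau,\eta,\xi)$,
\[
L_1(v,\alpha):=\eta\,dA_1(0)\cdot v+\xi\,dA_2(0)\cdot v .
\]

\begin{assumption}[hyperbolicity, noncharacteristic boundary]\label{a:1}
For $u$ near $0$ and $(\eta,\xi)\neq0$, the eigenvalues of $\eta A_1(u)+\xi A_2(u)$ are real, semisimple and of constant multiplicity. The matrix $A_2(0)$ is invertible. The rows of $B$ are independent, and their number is the number of positive eigenvalues of $A_2(0)$.
\end{assumption}

\subsection{Weak Kreiss--Lopatinskii condition}

For $\zeta=(\tau-i\gamma,\eta)\ne0$ with $\gamma\ge0$, let
\[
\cA(u,\zeta):=-iA_2(u)^{-1}\big((\tau-i\gamma)I+\eta A_1(u)\big).
\]
The stable subspace $E_-(\zeta)$ of $\cA(0,\zeta)$, defined for $\gamma>0$, extends continuously to $\gamma=0$ \cite{Kre70,Met00}. A real frequency is \emph{hyperbolic} if $\cA(0,\zeta)$ is diagonalizable with imaginary eigenvalues. Near such a frequency, and for small $u$, the distinct eigenvalues $i\xi_l(u,\zeta)$ and the eigenprojectors $\pi_l(u,\zeta)$ are smooth in $u$ and holomorphic in $\zeta$. For real $\zeta$, the $\xi_l$ and $\pi_l$ are real and $\partial_\tau\xi_l\neq0$. The normal group velocity is $\sv_l:=-1/\partial_\tau\xi_l$. The index $l$ is \emph{incoming} ($l\in\In$) if $\sv_l>0$ and \emph{outgoing} ($l\in\Out$) otherwise. The space $E_-$ is the sum of the incoming eigenspaces.

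\begin{assumption}[WR class]\label{a:2}
The set $\Upsilon$ of those $\zeta$ for which $\ker B\cap E_-(\zeta)\ne\{0\}$ is nonempty and consists of real hyperbolic frequencies. On $\Upsilon$, the Lopatinskii determinant $\Delta:=\det B_{|E_-}$ satisfies $\partial_\tau\Delta\neq0$.
\end{assumption}

Since $E_-(\tau-i\gamma,0)$ is constant, $\eta\ne0$ on $\Upsilon$. Hence $\Upsilon\cup\{0\}$ is a finite union of lines $\R\varphi$ with $\varphi=(c,1)$. We call these $\varphi$ the \emph{critical directions}.

Fix one of them and set $\sigma:=\tau-i\gamma-c\eta$. Near $\R\varphi$, the projector $\mathcal P(\zeta)$ onto $\ker B$ along $E_-(\zeta)$ is a meromorphic function of $\sigma/\eta$ with a simple pole:
\begin{equation}\label{eq:pole}
\mathcal P(\zeta)=-\frac\eta\sigma\,e\,\theta+O(1).
\end{equation}
The real column $e$ spans $\ker B\cap E_-(\varphi)$, and the real row $\theta$ spans the annihilator of $\ker B+E_-(\varphi)$.

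\subsection{Oscillations}

When they have no argument, $\xi_l,\pi_l,\sv_l$ are evaluated at $(0,\varphi)$. The \emph{lifts} of $\varphi$ are the frequencies $\alpha_l:=(\varphi,\xi_l)$, with phases $\phi_l:=\alpha_l\cdot z$. We set
\begin{equation}\label{eq:waves}
e_l:=\pi_le,\qquad \ell_l:=\theta\,\pi_lA_2(0)^{-1},\qquad
W_n:=\sum_{l\in\In}e^{in\phi_l}e_l,\qquad \Psi_n:=\sum_{l\in\Out}e^{-in\phi_l}\ell_l .
\end{equation}
Note that $e_l=0$ for $l\in\Out$ and $\ell_l=0$ for $l\in\In$. The boundary wave $W_n$ satisfies $L_0W_n=0$ and $BW_{n|x=0}=0$, and $\Psi_n$ is its counterpart for the adjoint problem.

\begin{definition}
Let $\alpha_3$ be a lift of $\varphi$. A \emph{transition} of ratio $q'\in\R\setminus\{0,1\}$ is a relation
\[
\alpha'+(q'-1)\,\alpha_3=q'\alpha'',
\]
where $\alpha'$ is an incoming lift and $\alpha''$ an outgoing lift, of any critical directions.
\end{definition}

\begin{assumption}[interaction]\label{a:3}
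Some critical direction $\varphi$ has three distinct lifts $\alpha_1,\alpha_2,\alpha_3$, with $\alpha_1$ incoming and $\alpha_2$ outgoing, such that the following holds with $q:=(\xi_1-\xi_3)/(\xi_2-\xi_3)$.
\begin{enumerate}
\item[i)] There is a real vector $r_3$ in the range of $\pi_3$ for which
\[
\mathsf J:=\ell_2\big(L_1(r_3,\alpha_1)e_1+(q-1)L_1(e_1,\alpha_3)r_3\big)\neq0 .
\]
\item[ii)] All transitions involve lifts of $\varphi$ only, and the sole transition of ratio $q$ is $\alpha_1+(q-1)\alpha_3=q\alpha_2$.
\item[iii)] If $q',q''$ are ratios of transitions, possibly equal, then $|q'|/|q'-1|\ne1/|q''-1|$.
\end{enumerate}
\end{assumption}

\begin{remark}\label{r:three}
The ratio $q$ need not be rational, so a transition exists even when $\varphi$ is nonresonant in the sense of \cite{CW17,Kil22}. Suppose that there are at most two critical directions and that $\varphi$ has exactly three lifts. In a transition, the three critical directions are either all distinct or all equal, hence equal here. The three lifts are distinct. There is thus only one transition, and conditions ii) and iii) reduce to $q\neq-1$.
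\end{remark}

\subsection{Main results}

For noninteger $r$, $C^r$ is the H\"older space in all the variables $z$.

\begin{theorem}\label{th:main}
Let Assumptions \ref{a:1}, \ref{a:2} and \ref{a:3} hold. There is $T>0$ such that, for all $r\in(1,2)$, $s\in\mathbb N$ and $\delta>0$, there exist $f,g\in C^r$ and two solutions $u,\tilde u\in C^r(\Omega_T)$ of \eqref{eq:main} with the following properties.
\begin{enumerate}
\item[i)] The functions $f,g,u,\tilde u$ vanish for $t\le0$ and have $C^r$ norm at most $\delta$. Moreover $f,u,\tilde u$ vanish for $x\ge1$.
\item[ii)] The functions $f,g,u$ are smooth for $t>0$, and $\tilde u-u\in H^s(\Omega_T)$.
\item[iii)] The solutions $u$ and $\tilde u$ differ on $\Omega_{T'}$ for every $T'\in(0,T]$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:uniq}
Let Assumptions \ref{a:1} and \ref{a:2} hold. There is $\delta>0$ with the following property. Let $r>2$, and let $u,\tilde u\in C^r([0,T]\times\T\times\R_+)$ solve \eqref{eq:main} with the same $f,g$ and the same value at $t=0$. If both vanish for $x\ge1$ and have $C^1$ norm at most $\delta$, then $u=\tilde u$.
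\end{theorem}

\section{Energy estimate and uniqueness}\label{s:energy}

Only Assumptions \ref{a:1} and \ref{a:2} are used in this section.

\subsection{Functional framework}

Let $\gamma\ge1$ and $\lambda:=|\zeta|$. A symbol $a(z,\zeta)$ defines the tangential operator
\[
\Op(a):=e^{\gamma t}a(z,D_t-i\gamma,D_y)e^{-\gamma t}.
\]
We write $a(D')$ for Fourier multipliers and differential operators. Let $\|w\|_k$ be the $L^2(\Omega)$ norm of $e^{-\gamma t}\lambda(D')^kw$, and $|w|_k$ the analogous norm of $w_{|x=0}$. The full weighted Sobolev space is $H^k_\gamma:=e^{\gamma t}H^k(\Omega)$.

Fix $\vartheta\in(0,1)$. We say that $a\in S^m$ if
\[
|\partial_z^\alpha\partial_{\tau,\eta}^\beta a|\le C_{\alpha\beta}\lambda^{m-|\beta|+\vartheta|\alpha|},
\]
and that $a\in\Gamma^m$ if both $a$ and $\nabla_za$ belong to $S^m$. We use the standard calculus \cite[Chapter 18]{Hor85}. Replacing a product or an adjoint by its principal term makes an error whose order is lower by $1-\vartheta$. The gain is a full order when the right factor, or the symbol whose adjoint is taken, lies in a class $\Gamma^m$. Operators of negative order have a norm that tends to $0$ as $\gamma\to\infty$.

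\subsection{The energy estimate}

The following inequality is that of Coulombel \cite{Cou04}, see also \cite{Cor23}. We need it for coefficients that depend on the frequency, and therefore give a proof.

\begin{proposition}\label{p:energy}
There is $\delta_0>0$, depending only on the system, such that the following holds. Let $v\in\Gamma^0$ be real, with $v=0$ for $x\ge2$ and $|v|+|\nabla_zv|\le\delta_0$. Let $\cC\in S^0$ and $P:=\partial_x-\Op(\cA(v,\zeta)+\cC)$. Then, for $\gamma\ge\gamma_0$ and $\|w\|_2+\|\partial_xw\|_1<\infty$,
\begin{equation}\label{eq:energy}
\gamma\|w\|_0^2+|w|_0^2\le C\big(\gamma^{-3}\|Pw\|_1^2+\gamma^{-2}|Bw|_1^2\big).
\end{equation}
The same is true for several copies of the system coupled through $\cC$. The constants $C,\gamma_0$ are controlled by finitely many seminorms of $v$ and $\cC$, whose number depends only on $\vartheta$.
\end{proposition}

\begin{proof}
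By density we may assume $w\in H^\infty_\gamma$. Choose cutoff functions $\chi_0,\dots,\chi_3$ of $\zeta$, homogeneous of degree $0$ and with values in $[0,1]$. They are equal to $1$ near $\Upsilon$ and supported in a small conic neighborhood of it, and $\chi_{k+1}=1$ near $\supp\chi_k$.

\emph{Step 1: away from $\Upsilon$.} The boundary operator $(B,\chi_0I)$ is injective on $E_-(\zeta)$ for every $\zeta$. The construction of Kreiss \cite{Kre70}, valid under Assumption \ref{a:1} by \cite{Met00} (see also \cite{Met01,BS07}), thus gives for small $u$ a smooth Hermitian matrix $\Sigma(u,\zeta)$ of degree $0$ with
\[
\Sigma+C(B^*B+\chi_0^2I)>0,\qquad \Re(\Sigma\cA)=\sum_kV_k^*\diag(\gamma H_k,\lambda H'_k)V_k .
\]
The sum is finite, $V_k,H_k,H'_k$ are smooth of degree $0$, and $H_k$, $H_k'$, $\sum V_k^*V_k$ are positive definite. Evaluated at $u=v$, these symbols belong to $\Gamma^0$. We pair $Pw$ with $\Re\Op(\Sigma)w$ and use G\aa rding's inequality. For large $\gamma$ this gives
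\begin{equation}\label{eq:kreiss}
\gamma\|w\|_0^2+|w|_0^2\lesssim\gamma^{-1}\|Pw\|_0^2+|Bw|_0^2+|\chi_0(D')w|_0^2 .
\end{equation}

\emph{Step 2: the outgoing component.} Near $\supp\chi_3$ there is a smooth invertible matrix of degree $0$, with blocks of rows $U_-$ and $U_+$, such that $U_\pm\cA=\omega_\pm U_\pm$. Here $\omega_-$ and $\omega_+$ are diagonal and contain respectively the incoming and the outgoing eigenvalues. The entries of $\omega_+$ have the form $\gamma h+i\xi$, with $h>0$ of degree $0$ and $\xi$ real of degree $1$. We extend them in this form to all $\zeta$.

We claim that there are $Z_1\in S^{-1}$ and $\cC_+\in S^0$ such that, with
\[
Z:=\Op(\chi_3U_++Z_1),\qquad P_+:=\partial_x-\Op(\omega_++\cC_+),
\]
the operator $P_+Z-ZP$ has a symbol $\mathsf r\in S^0$ which is of order $-1$ near $\supp\chi_2$.

For $Z_1=0$ and $\cC_+=0$ we have $\mathsf r\in S^0$. Suppose that $\mathsf r$ has order $m\le0$ near $\supp\chi_2$, and write there $\mathsf r=\mathsf r_+U_++\mathsf r_-U_-$. The spectra of $\omega_+$ and $\omega_-$ are separated, so the equation $\omega_+Z'-Z'\omega_-=\mathsf r_-$ has a solution $Z'$ of order $m-1$. After a cutoff, we add $\mathsf r_+$ to $\cC_+$ and $Z'U_-$ to $Z_1$. This lowers the order of $\mathsf r$ by $1-\vartheta$ on a slightly smaller neighborhood. Finitely many iterations prove the claim.

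Consequently $F:=P_+Zw$ satisfies
\[
\|F\|_0+\|\chi_2(D')F\|_1\lesssim \mathcal N:=\|Pw\|_1+\|w\|_0 .
\]

\emph{Step 3: its trace is smoother.} Integration in $x$ gives $|X|_k\lesssim\gamma^{-1/2}\|P_+X\|_k$ for $k=0,1$. The hyperbolic equation $P_+X_1=\chi_2(D')F$ can be solved from $x=+\infty$, and $|X_1|_1\lesssim\gamma^{-1/2}\mathcal N$.

For $X_2:=Zw-X_1$ we use the temperate weight
\[
\varpi(x,\zeta):=\lambda^{2\chi_1(\zeta)-(1-x/2)_+}.
\]
Since $\omega_+$ is independent of $z$ for $x\ge2$, the calculus gives, up to an operator of negative order,
\[
\varpi(D')P_+\varpi(D')^{-1}=P_+-\mathbf 1_{x<2}\Op\big(\tfrac12\log\lambda-i\,\partial_\zeta\log\varpi\cdot\partial_{z'}\omega_+\big).
\]
The last term of the symbol is bounded by $C\delta_0\log\lambda$. For small $\delta_0$ and large $\gamma$, the operator $\Op(\cdots)$ has a nonnegative real part by G\aa rding's inequality. The $L^2$ estimate for $P_+$ therefore holds for the conjugated operator as well. Now $\varpi\le1$ on $\supp(1-\chi_2)$, and $\varpi(0,\zeta)=\lambda$ on $\supp\chi_0$. Hence $|\chi_0(D')X_2|_1\lesssim\gamma^{-1/2}\|F\|_0$. Altogether,
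\begin{equation}\label{eq:out}
|\Op(\chi_0U_+)w|_1\lesssim\gamma^{-1/2}\mathcal N+|w|_0 .
\end{equation}

\emph{Step 4: the boundary equation.} The determinant of the square matrix $\binom B{U_+}$ is a Lopatinskii determinant at the state $u$. Near $\Upsilon$ the latter can be chosen holomorphic in $\zeta$ and real for real $\zeta$. Its simple root therefore persists as $\tau-i\gamma=c(u)\eta$, with $c(u)$ real. It follows that
\[
\lambda^{-1}\big(\gamma+i(\tau-c(u)\eta)\big)\binom B{U_+}^{-1}
\]
is smooth of degree $0$ near the corresponding line. We work on each component of $\supp\chi_0$, and use the energy estimate for the scalar operator $\Op(\gamma+i(\tau-c(v)\eta))$. This gives
\[
\gamma|\chi_0(D')w|_0\lesssim|Bw|_1+|\Op(\chi_0U_+)w|_1+|w|_0 .
\]
We insert this and \eqref{eq:out} in \eqref{eq:kreiss}, and absorb the remaining norms of $w$ for large $\gamma$.
\end{proof}

\subsection{Proof of Theorem \ref{th:uniq}}

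We may assume $r<3$. The difference $w:=\tilde u-u$ solves
\[
\partial_xw-\cA(\tilde u,D')w+\mathcal Ew=0,\qquad Bw_{|x=0}=0,
\]
with $\mathcal E\in C^{r-1}$. As $w=\partial_tw=0$ at $t=0$, its extension by zero to $t<0$ is in $H^2(\Omega_T)$. Extend $\tilde u$ and $\mathcal E$ to all real $t$ and $x$, keeping their regularity and the bound $\|\tilde u\|_{C^1}\lesssim\delta$.

Choose $\vartheta\in(2/r,1)$. Let $v$ and $-\cC$ be the mollifications of $\tilde u$ and $\mathcal E$ at scale $\lambda^{-\vartheta}$, by a kernel supported in the unit ball whose moments of order $1$ and $2$ vanish. Proposition \ref{p:energy} applies if $\delta$ is small. The error symbol $a:=\cA(\tilde u,\zeta)-\mathcal E-\cA(v,\zeta)-\cC$ satisfies
\[
\lambda|\partial^\beta_{\tau,\eta}a|+|\nabla_z\partial^\beta_{\tau,\eta}a|\lesssim\lambda^{-\kappa'-|\beta|}
\]
for some $\kappa'>0$. Symbols of negative order have kernels dominated by an integrable function of the difference of the variables, so $\|\Op(a)X\|_1\lesssim\|X\|_0$.

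Let $\chi(t)$ be equal to $1$ for $t\le T'<T$ and to $0$ near $T$. Then \eqref{eq:energy} gives $\gamma^2\|\chi w\|_0\lesssim\|\chi'w\|_1$ for large $\gamma$. Letting $\gamma\to\infty$ shows that $w=0$ for $t\le T'$. \qed

\subsection{Smooth solutions of the perturbation equation}

Let $\cR F$ be the solution of $L_0w=F$, $Bw_{|x=0}=0$ given by the Fourier--Laplace transform. For constant coefficients, \eqref{eq:energy} holds frequency by frequency, and by homogeneity for every $\gamma\ge1$. Thus $\cR$ is causal and $\|\cR F\|_k\lesssim\|F\|_{k+1}$.

Let $b$ be smooth and compactly supported in $\{0<t<1,\ x<1\}$, with $|b|+|\nabla b|\le\delta_0/2$. The function $b+w$ solves \eqref{eq:main} with the same $f,g$ as $b$ if and only if $Bw_{|x=0}=0$ and
\[
\partial_xw-\cA(b+w,D')w+\mathcal E(b,w,\nabla b)w=0,
\]
where $\mathcal E$ is smooth, and linear in its last argument. Let $\chi(t,x)$ be a cutoff equal to $1$ for $|t|,x\le1$ and supported in $\{|t|,x<2\}$. We shall study
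\begin{equation}\label{eq:pert}
\partial_xw-\cA(b+\chi w,D')w+\mathcal E(b,w,\nabla b)w=A_2(0)^{-1}h,\qquad Bw_{|x=0}=0,
\end{equation}
where $h$ is smooth and compactly supported in $\{0<t<1,\ x<1\}$.

Fix $\gamma$, and let $\cH$ be the space of elements of $H^\infty_\gamma$ that vanish for $t\le0$. By a \emph{solution} of \eqref{eq:pert} we mean $w\in\cH$ with $|\chi w|+|\nabla(\chi w)|<\delta_0/2$. Let $C_0\ge1$ be larger than all propagation speeds of the system near $u=0$. In particular $C_0>|\sv_l|$.

\begin{proposition}\label{p:smooth}
Let $(b,h)$ depend linearly on a parameter $\mu$ in a compact subset of a finite-dimensional space, up to a fixed additive term.
\begin{enumerate}
\item[i)] There is at most one solution, and its restriction to $\Omega_T$ depends only on that of $(b,h)$. If $h$ vanishes for $x\ge C_0t$, so does the solution.
\item[ii)] The set of $\mu$ for which a solution exists is open, and the solution depends continuously on $\mu$ in $\cH$.
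\item[iii)] There is $s_0$ such that any set of solutions bounded in $H^{s_0}_\gamma$ is bounded in $\cH$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first part of i) follows from \eqref{eq:energy}, as in the preceding proof. The second is the finite speed of propagation for the Cauchy problem, since $w$ solves a homogeneous linear hyperbolic system with smooth coefficients in $\{x>C_0t\}$.

For ii), we first solve $Pw=F$, $Bw_{|x=0}=0$, when $v$ and $\cC$ are smooth compactly supported functions of $z$. Boundary data are then handled by lifting. Conjugation by $\lambda(D')^k$ only changes $\cC$. Hence \eqref{eq:energy} holds with all indices shifted by $k$, for weights $\gamma'\ge\gamma_k$.

Let $\psi\in C_c^\infty(\R;[0,1])$ be equal to $1$ near $0$. Multiply $v$ and $\cC$ by $\varrho\,\psi(\nu\lambda)$, with $\varrho\in[0,1]$ and $\nu>0$. The resulting operators $P_{\varrho,\nu}$ satisfy the estimates uniformly, and differ from $A_2(0)^{-1}L_0$ by tangentially smoothing operators. For fixed $\nu$ and $k\ge3$, the operators $P_{\varrho,\nu}\cR$ are therefore bounded for $\|\cdot\|_k$, continuous in $\varrho$, and uniformly bounded from below. They are invertible for $\varrho=0$, hence for $\varrho=1$. A weak limit as $\nu\to0$ solves the linear problem.

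If $F\in\cH$, this solution does not depend on the large weight $\gamma'$. Indeed, the difference of the solutions for $\gamma'$ and $\gamma''\in[\gamma',\gamma'+1]$, divided by $1+e^{(\gamma''-\gamma')t}$, solves a homogeneous problem to which \eqref{eq:energy} applies. Letting $\gamma'\to\infty$ shows that $w=0$ for $t\le0$. Since $L_0w-A_2(0)F$ is smooth and compactly supported, the bound for $\cR$ gives $w\in\cH$.

The inverse is tame. To see this, apply \eqref{eq:energy} to $(\partial'^\alpha w)_{|\alpha|\le k}$, and include in $\cC$ the commutators in which a single derivative falls on $v$. By the Gagliardo--Nirenberg inequalities, the other commutators are bounded in $\|\cdot\|_1$ by
\[
C_k\big(\|w\|_{H^k}+\|(v,\cC)\|_{H^{k+2}}\|w\|_{W^{1,\infty}}\big),
\]
with weighted norms on the support of the coefficients. Normal derivatives are given by the equation. The first term is absorbed for a weight $\gamma'$ that depends only on $k$ and on a fixed norm of the coefficients. The bound for $\cR$ then restores the weight $\gamma$, with a fixed loss of derivatives.

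The space $\cH$ is tame, by Seeley's extension theorem. The Nash--Moser theorem \cite[Theorem III.1.1.1]{Ham82} states that a smooth tame map, whose derivatives have a smooth tame family of inverses, is locally invertible with a smooth inverse. Applied to \eqref{eq:pert}, with $\mu$ as an additional variable, it gives ii).

For iii), suppose that the solutions are bounded in $H^{k-1}_\gamma$ with $k>s_0$, and differentiate \eqref{eq:pert} tangentially up to order $k$. The nonprincipal terms containing a derivative of $w$ of order $k$ or $k-1$ go into $\cC$, whose relevant seminorms are bounded if $s_0$ is large. The others are bounded in $\|\cdot\|_1$. Estimate \eqref{eq:energy} and the equation then give an $H^k$ bound on $\{t\le2\}$. Only such local bounds are used in this argument, so it can be iterated. The bound for $\cR$ concludes the proof.
\end{proof}

\section{The background and the high frequencies}\label{s:back}

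\subsection{Stages and steps}

One step of each stage changes the frequency without resonance. Its efficiency is measured by the rational function
\begin{equation}\label{eq:Q}
Q(X):=\sum_{l\in\In,\ l'\in\Out}\frac{\ell_{l'}\big(L_1(r_3,\alpha_l)e_l+(X-1)L_1(e_l,\alpha_*)r_3\big)}{\xi_l-\xi_*-X(\xi_{l'}-\xi_*)},\qquad\alpha_*:=(\varphi,\xi_*).
\end{equation}
For $\xi_*=\xi_3$, only the denominator with $(l,l')=(1,2)$ vanishes at $X=q$, and its numerator there is $\mathsf J$. So $Q$ has a pole whenever $\xi_*$ is close to $\xi_3$. If $\alpha_3$ is outgoing we take $\xi_*:=\xi_3$. Otherwise we take $\xi_*$ close to $\xi_3$ and different from every $\xi_l$. In both cases $\xi_*\ne\xi_l$ for $l\in\In$, and there is an integer $d_0$ such that $|Q(X)|\gtrsim|X|^{d_0}$ for small $X$.

Fix $r\in(1,2)$ and a number $\kappa\ge0$, which is arbitrary until Section \ref{s:gas}. Choose $\eps>0$ with
\[
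\eps\le10^{-3},\qquad\eps<2-r,\qquad d_0\eps^2\le1/2 .
\]
Then choose an integer $s\ge\max(s_0,9\eps^{-2})$, large in terms of $\eps$. Set
\[
N_j:=\exp\big((1+\eps^2)^j\big),\qquad\rho_j:=N_j^{-(1+2\eps)s},\qquad m_*:=\lceil3s\eps\rceil .
\]
We only use indices $j\ge j_0$, where $j_0$ is chosen last. Constants may depend on $\eps$ and $s$, but not on $j$ or on the number of stages. Within stage $j$ we write $N:=N_j$ and $\Nb:=N_{j+1}=N^{1+\eps^2}$.

A \emph{window} is a set
\[
\cW(T):=\{T\le t+\kappa x\le2T,\ x\le2C_0t\}.
\]
On it we have $t\ge\underline T:=T/(1+2C_0\kappa)$. Fix $R$ so large that
\begin{equation}\label{eq:sep}
t+x/|\sv_l|\le\underline T/2\quad\text{on }\cW(T/R),\text{ for every }l .
\end{equation}
Stage $j$ has the windows $\cW(T_m)$, where $T_m:=R^{m-(m_*+3)j}$ and $0\le m\le m_*+2$. They follow one another in time. The time $t_j:=3T_{m_*+2}$ lies after stage $j$ and before stage $j-1$.

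We write $g=\Ot(X)$ if $g$ is a smooth function of $(t,x)$ with $|\partial^\alpha g|\le X(\log N)^{C_\alpha}$ for all $\alpha$. Note that $1/T_m\le(\log N)^C$.

The background of stage $j$ is $b_j:=\sum_{m=0}^{m_*+1}2\Re(\mu_m\mathfrak b_m)$, with complex $|\mu_m|\le1$ and
\begin{equation}\label{eq:b}
\mathfrak b_m:=\sa_m\,\Theta(x/t)\,S_m(t+\kappa x)\,e^{ik_m\phi_3}r_3\quad(t>0),\qquad\mathfrak b_m:=0\quad(t\le0).
\end{equation}
For $m=1$, the phase $\phi_3$ is replaced by $\alpha_*\cdot z$. The cutoff $\Theta$ equals $1$ on $[0,3C_0/2]$ and $0$ on $[2C_0,\infty)$, and $S_m$ is supported in $(T_m,2T_m)$. The amplitudes and the integers $k_m$ satisfy
\[
\sa_m=N^{-4},\quad |k_m|\lesssim\Nb\quad(m=0,1),\qquad\qquad\sa_m=N^{-2+\eps},\quad |k_m|\sim N\quad(m\ge2).
\]
Finally $S_m=\Ot(1)$ for $m\ge1$, while $S_0(t)=\Ot(1)e^{-i\nu_0t}$ with $|\nu_0|\le2N^{15\eps}$. The precise choices are made in Section \ref{s:stage}. The step $m_*+2$ is not part of the background and only serves as a test function.

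The leading term of $L_0\mathfrak b_m$ vanishes for $m\ne1$, because $r_3$ is polarized. Hence, for some $c>0$,
\begin{equation}\label{eq:bbound}
|\partial^\alpha b_j|\lesssim N^{-1/2}\,\Nb^{|\alpha|-1},\qquad\|b_j\|_{C^r}+\|L(b_j,\partial)b_j\|_{C^r}\le N^{-c}.
\end{equation}

\subsection{Control of the high frequencies}

The next proposition is the only place where the loss of derivatives has to be confronted uniformly in the number of stages. It uses the fact that stage $j$ is a smooth coefficient for the frequencies above $N_j^{1+\eps}$.

\begin{proposition}\label{p:high}
There is $\gamma$ such that, for every small $\delta_1>0$, the following holds if $j_0$ is large. Let $b$ be a finite sum of stages $b_j$, and $\|h\|_{H^{s+1}_\gamma}\le N_{j_0}^{-1}$. Let $w$ be a solution of \eqref{eq:pert} such that
\[
\|w\|_{H^s_\gamma}\le\delta_1,\qquad\|\mathbf 1_{t\le t_j}w\|_0\le\rho_j\quad\text{whenever }b_j\ne0 .
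\]
Then $\|w\|_{H^s_\gamma}\le\delta_1/2$.
\end{proposition}

\begin{proof}
Once $\gamma$ is fixed, we take $\delta_1$ so small that $w$ and $\chi w$ are much smaller than $\delta_0$ in $C^{s-2}(\supp\chi)$. The choice of $\gamma$ below only uses this bound. By interpolation, for the stages that are present,
\begin{equation}\label{eq:interp}
\|w\|_{H^{s-k}(\Omega_{t_j})}\lesssim N_j^{-(1+2\eps)k},\qquad0\le k\le s .
\end{equation}
Let $\mathbf w:=(\partial'^\alpha w)_{|\alpha|\le s}$ and $k_*:=\lceil3/\eps\rceil$. Differentiating \eqref{eq:pert} gives the principal term $(\partial_x-\cA(b+\chi w,D'))\mathbf w$ and products
\[
\Phi(z,b,w)\prod\partial^{\beta}b\prod\partial'^{\beta'}w
\]
of total order at most $s+1$, with $\Phi$ smooth. Each product has at least one factor in $w$. It has at least two if no derivative of $b$ occurs.

\emph{Products without a factor $\partial'^{\beta'}w$ of order $\ge s-k_*$.} We differentiate them once more and estimate the highest factor in $w$ in $L^2$, the others in $L^\infty$. Without a derivative of $b$ we get $O(\delta_1^2)$. If the factors in $b$ have total order $k\ge1$, then \eqref{eq:bbound} and \eqref{eq:interp} bound the contribution of stage $j$ by
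\[
\Nb^{k-1}N^{-(1+2\eps)\max(k_*,k-2)}\le\Nb N^{-\eps k_*}\le N^{-1}.
\]

\emph{The other products.} They have the form $a(z)\partial'^{\beta'}w$, where $a$ has total order $k\le s+1-|\beta'|\le k_*+1$. Here $\partial'^{\beta'}w$ is the image of $\mathbf w$ by a Fourier multiplier of order $|\beta'|-s\le1-k$.

Let $\Lambda_j:=N_j^{1+\eps}$, and let $\psi$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. In these products and in the principal term, we replace $b$ by the symbol
\[
b^\sharp(z,\zeta):=\sum_j\big(1-\psi(\lambda/\Lambda_j)\big)b_j(z).
\]
Take $\vartheta:=(1+\eps^2)/(1+\eps)$. On the support of the $j$th term we have $N_{j+1}\le\lambda^\vartheta$. By \eqref{eq:bbound}, $v:=b^\sharp+\chi w$ is bounded in $\Gamma^0$ and satisfies the smallness condition of Proposition \ref{p:energy}. The modified products take the form $\Op(\cC)\mathbf w$, with $\cC$ bounded in $S^0$. These statements hold for all the seminorms needed in Proposition \ref{p:energy} if $s$ is large, and they are uniform in $b$. We let $\gamma$ be the corresponding $\gamma_0$.

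The error made in this replacement is $\sum_j\Op(a_j)w$. The symbol $a_j$ is supported in $\supp b_j\times\{\lambda\le2\Lambda_j\}$ and is smooth in $\zeta$ at scale $\Lambda_j$. The kernels of $\Op(a_j)$ and $\partial'\Op(a_j)$ are therefore bounded by
\[
C_K\Lambda_j^{s+4}(1+\Lambda_j|z'-z''|)^{-K}\quad\text{for every }K.
\]
The support of $b_j$ is at distance at least $(\log N_j)^{-C}$ from $\{t\ge t_j\}$. Hence
\[
\|\Op(a_j)w\|_1\lesssim\Lambda_j^{s+2}\rho_j+N_j^{-1}\lesssim N_j^{-1}.
\]

Estimate \eqref{eq:energy} now gives $\|w\|_s\lesssim\delta_1^2+\sum_{j\ge j_0}N_j^{-1}$. The normal derivatives are obtained one after the other from \eqref{eq:pert}. In this process the nonprincipal products have total order at most $s$. As above they are $O(\delta_1^2)$, or $O(\Nb^{k-1}N^{-(1+2\eps)k})=O(N^{-1})$ on each stage. So the same bound holds in $H^s_\gamma$. It remains to take $\delta_1$ small, then $j_0$ large.
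\end{proof}

From now on $\gamma$ and $\delta_1$ are fixed.

\section{Instability}\label{s:inst}

\subsection{The amplified part of the solution operator}

For a critical direction $\varphi$, define
\begin{equation}\label{eq:Rphi}
\begin{gathered}
\cR_\varphi F:=\sum_{n\in\mathbb Z}\sum_{l\in\In}a_n(t-x/\sv_l)\,e^{in\phi_l}e_l,\\
a_n'(t)=in\sum_{l\in\Out}\int_{\T\times\R_+}\big(e^{-in\phi_l}\ell_lF\big)(t+x/\sv_l,y,x)\,dy\,dx,\qquad a_n(-\infty)=0 .
\end{gathered}
\end{equation}
Like $\cR$, this is a tangential Fourier multiplier with values in the operators on $L^2(\R_+)$. At $\zeta=(\tau-i\gamma,n)$, its kernel is
\begin{equation}\label{eq:kernel}
\frac n\sigma\sum_{l\in\In,\ l'\in\Out}e^{i(n\xi_l-\sigma/\sv_l)x}\,e_l\,\ell_{l'}\,e^{-i(n\xi_{l'}-\sigma/\sv_{l'})x'} .
\end{equation}

\begin{lemma}\label{l:R}
We have $\|\cR_\varphi(\zeta)\|\lesssim|n|/|\sigma|$ and $\|\cR(\zeta)-\sum_{\varphi'}\cR_{\varphi'}(\zeta)\|\lesssim1+|n|^{1/2}$, where the sum runs over the critical directions.
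\end{lemma}

\begin{proof}
The exponentials in \eqref{eq:kernel} decay at a fixed rate, which gives the first bound. Outside a conic neighborhood of $\Upsilon$, all the operators are bounded, by \eqref{eq:kreiss} in the case of $\cR$.

Near $\R\varphi$ we diagonalize the equation. The outgoing part of $\widehat{\cR F}$ is obtained by integration from $x=+\infty$, and its trace is
\[
w_+=-\sum_{l\in\Out}\int_0^\infty e^{-i\xi_l(0,\zeta)x}\pi_l(0,\zeta)A_2(0)^{-1}\widehat F\,dx .
\]
The full trace is $\mathcal P(\zeta)w_+$, and the incoming part is obtained by integration from $x=0$. By \eqref{eq:pole}, and up to a bounded operator, $\cR(\zeta)$ has the kernel \eqref{eq:kernel} with $\xi_l(0,\zeta)$ in place of $n\xi_l-\sigma/\sv_l$. These exponents differ by $O(|\sigma|^2/|n|)$. The two kernels thus differ by $O(\min(|\sigma|,|n|/|\sigma|))=O(|n|^{1/2})$ in operator norm.
\end{proof}

Multiplying \eqref{eq:pert} by $A_2(0)$, we write it as
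\begin{equation}\label{eq:duhamel}
w=\cR\big(\cV[b]w+\mathcal Q(b,w)+h\big).
\end{equation}
Here $\mathcal Q$ is at least quadratic in $(w,\partial'w)$ and is supported in $\supp\chi$. The operator $\cV[b]$ is a tangential differential operator of order one, with coefficients supported in $\supp b$. Its part linear in $b$ is
\begin{equation}\label{eq:Vlin}
\cV'[b]w=-L_1(b,\partial)w-L_1(w,\partial)b+(dA_2(0)\cdot b)A_2(0)^{-1}L_0w .
\end{equation}
Within stage $j$, let $\Pi$ be the projector onto the frequencies $\lambda\le N^{1+3\eps}$, and set
\[
\cV_m:=\cV[2\Re(\mu_m\mathfrak b_m)],\qquad\cV_m^+:=\cV'[\mathfrak b_m],\qquad\cT_m:=\Pi\cR\cV_m\Pi,\qquad\cT_m^+:=\Pi\cR\cV_m^+\Pi .
\]
Operator norms refer to $\|\cdot\|_0$. By Lemma \ref{l:R},
\begin{equation}\label{eq:norms}
\begin{gathered}
\|\Pi\cR\|\lesssim N^{1+3\eps},\qquad\|\cT_0\|+\|\cT_1\|\le N^{-1},\\
\|\cV_m\Pi\|\lesssim N^{-1+5\eps},\qquad\|\cT_m\|\lesssim N^{8\eps}\qquad(m\ge2).
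\end{gathered}
\end{equation}

\subsection{A step does not feed itself}

The operators $\cT_m$ may be large, but they are almost nilpotent. The oscillatory integrals in the proof are the ones behind the amplification factors of \cite{Wil19}.

For $m\ge2$, let $\mathsf D_m$ be the projector onto the Fourier modes $n$ in $y$ for which $|n/k_m|$ is within $c_1$ of $1/|q'-1|$, for the ratio $q'$ of some transition. Define $\mathsf E_m$ in the same way with $|q'|/|q'-1|$. By Assumption \ref{a:3} iii), we can fix $c_1>0$ so that $\mathsf D_m\mathsf E_m=0$ and $\mathsf E_m$ only retains modes $|n|\sim N$.

\begin{lemma}\label{l:nil}
For $m,m'\ge2$,
\begin{equation}\label{eq:TT}
\cT_m\cT_{m'}=\Pi\cR_\varphi\mathsf E_m\cV_m\mathsf D_m\cT_{m'}+O(N^{-1/4+16\eps}).
\end{equation}
Consequently $\|\cT_m^3\|\le N^{-1/5}$ and $\|(1-\cT_m)^{-1}\|\lesssim N^{16\eps}$.
\end{lemma}

\begin{proof}
Let $\cR^\flat_{\varphi'}$ be the restriction of $\Pi\cR_{\varphi'}$ to $|\sigma|\le N^{1/4}$, $|n|\ge N^{3/4}$. By Lemma \ref{l:R},
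\[
\Pi\cR=\sum_{\varphi'}\cR^\flat_{\varphi'}+O(N^{3/4+3\eps}).
\]
Up to the error in \eqref{eq:TT}, we may make this replacement on both sides, and replace $\cV_m$ by its part linear in $b$.

Consider then $\cR^\flat_{\varphi''}\cV_m^+\cR^\flat_{\varphi'}$. The conjugate part is treated in the same way, with $-k_m$. This operator maps the mode $n$ to the mode $n+k_m$. By \eqref{eq:kernel}, its middle factor is an integral operator between two intervals of time frequencies of length $O(N^{1/4})$. Its kernel is a sum of Fourier integrals over $\{t\in\R,\ x>0\}$, with compactly supported amplitudes $\Ot(N^{-1+4\eps})$. The frequency of each integral is, up to $O(N^{1/4})$, the vector
\[
n\alpha'+k_m\alpha_3-(n+k_m)\alpha'',
\]
where $\alpha'$ is an incoming lift of $\varphi'$ and $\alpha''$ an outgoing lift of $\varphi''$. The $y$ component of this vector is zero.

This vector is $k_m$ times a nonconstant affine function of $n/k_m$. It can vanish only if $n=0$, if $n+k_m=0$, or if there is a transition of ratio $(n+k_m)/n$. Recall that $|n|,|n+k_m|\ge N^{3/4}$. By Assumption \ref{a:3} ii), the vector has length $\gtrsim N^{3/4}$ unless $\varphi'=\varphi''=\varphi$, the mode $n$ is retained by $\mathsf D_m$, and the mode $n+k_m$ is retained by $\mathsf E_m$.

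When the length is $\gtrsim N^{3/4}$, one integration by parts in $t$ or $x$ gains $N^{-3/4}$. The Hilbert--Schmidt norm of the middle factor is then $O(N^{-1/2}N^{-1+5\eps})$, which is an admissible error. The remaining terms are the same on both sides of \eqref{eq:TT}. This proves \eqref{eq:TT}.

Since $\mathsf D_m\mathsf E_m=0$, we get $\mathsf D_m\cT_m^2=O(N^{-1/4+16\eps})$. Using \eqref{eq:TT} again gives $\cT_m^3=O(N^{-1/4+24\eps})$. Finally $(1-\cT_m)^{-1}=(1+\cT_m+\cT_m^2)(1-\cT_m^3)^{-1}$.
\end{proof}

\subsection{Geometric optics for the adjoint problem}

For a row $G$ and a column $w$, let $\langle G,w\rangle:=\int_\Omega Gw$. We call \emph{negligible} a quantity that can be made $O(N^{-K})$, for any prescribed $K$, by truncating the expansions below at a high enough order.

\begin{lemma}\label{l:wkb}
Let $T=T_m$ and $N\lesssim|n|\lesssim\Nb$. Let
\[
G=\sum_\xi g_\xi(t,x)\,e^{-i(n\varphi\cdot z'+\xi x)}
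\]
be a sum of a bounded number of terms, with real $|\xi|\lesssim\Nb$ and $g_\xi=\Ot(1)$ supported in $\cW(T)$. Assume that each $\xi$ is either equal to some $n\xi_l$ or at distance $\gtrsim N$ from all of them. Then there is $\psi=\sum_l\psi_l(t,x)e^{-in\phi_l}$ such that
\begin{equation}\label{eq:dual}
\langle G,\Pi\cR F\rangle=\langle\psi,F\rangle+(\text{negligible})\,\|F\|_1
\end{equation}
for every $F$ supported in $\cW(T/R)$. On $\cW(T/R)$, the following holds.
\begin{enumerate}
\item[a)] If $|n|\sim N$, then $\psi_l=\beta(t-x/\sv_l)\ell_l+\Ot(1)$ for $l\in\Out$ and $\psi_l=\Ot(1)$ for $l\in\In$, where
\[
\beta(t):=in\int_t^\infty\mathfrak g(t')\,dt',\qquad\mathfrak g(t):=\sum_{l\in\In}\int_0^\infty g_{n\xi_l}(t+x/\sv_l,x)\,e_l\,dx .
\]
\item[b)] If no $\xi$ equals $n\xi_l$ with $l\in\In$, then $\psi=\beta_0\Psi_n$ for a constant $\beta_0$. Up to a negligible error, $|n\langle G,W_n\rangle|\lesssim|\beta_0|$.
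\end{enumerate}
\end{lemma}

\begin{proof}
This is the construction of \cite{CG10}, run backward in time. In this proof the matrices are evaluated at $u=0$. We solve in $\{t\ge0\}$, up to negligible errors,
\[
-\partial_t\psi-\partial_y\psi\,A_1-\partial_x\psi\,A_2=G,\qquad(\psi A_2)_{|x=0}=0\ \text{ on }\ker B,
\]
with $\psi=0$ for large $t$.

\emph{The interior equation.} A noncharacteristic term of $G$ is solved by inverting the symbol of $L_0$ and iterating. The result is $\Ot(N^{-1})$ and is supported in $\cW(T)$. A term with $\xi=n\xi_l$ is solved by the Lax expansion in powers of $1/n$. The polarized amplitudes are transported backward along the rays $dx/dt=\sv_l$. They vanish for large $t$, and also at $x=0$ if $l\in\Out$. All the amplitudes are $\Ot(1)$. Those with $l\in\Out$ are supported in $\{t-x/\sv_l\ge\underline T\}$.

For $l\in\In$, the leading amplitude satisfies
\[
-(\partial_x+\sv_l^{-1}\partial_t)(\psi_lA_2e_l)=g_{n\xi_l}e_l .
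\]
Hence, at this point, the restriction of $(\psi A_2)_{|x=0}$ to $\ker B$ is $d(t)e^{-in\varphi\cdot z'}$, for a linear form $d=\Ot(1)$ with $d(t)e=\mathfrak g(t)+\Ot(N^{-1})$.

\emph{The boundary condition.} We cancel this defect by adding the homogeneous solution whose tangential Fourier transform is
\[
-\widehat d\,\mathcal P(\zeta)\sum_{l\in\Out}e^{-i\xi_l(0,\zeta)x}\pi_l(0,\zeta)A_2^{-1}.
\]
We factor out $e^{-i(n\xi_l-\sigma/\sv_l)x}$ and expand the rest in powers of $\sigma$ and $1/n$. On the amplitudes, $\sigma$ acts as $i\partial_t$, its inverse acts as $i\int_t^\infty$, and $e^{i\sigma x/\sv_l}$ replaces $t$ by $t-x/\sv_l$. By \eqref{eq:pole}, the polar term is
\[
\sum_{l\in\Out}\Big(in\int_{t-x/\sv_l}^\infty d(t')e\,dt'\Big)\,e^{-in\phi_l}\ell_l .
\]
The other terms are $\Ot(1)$ and involve only derivatives of $d$ at $t-x/\sv_l$.

Green's formula now gives $\langle G,\cR F\rangle=\langle\psi,F\rangle$, up to a negligible multiple of $\|\cR F\|_0+|\cR F|_0\lesssim\|F\|_1$. Each tangential derivative of $G$ costs $O(\Nb)$, so the insertion of $\Pi$ makes a negligible error. The noncharacteristic terms vanish on $\cW(T/R)$. This proves \eqref{eq:dual} and a).

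In case b), $d$ is supported in $\{t\ge\underline T\}$. Therefore $\psi=\beta_0\Psi_n$ wherever $t+x/|\sv_l|<\underline T$ for all $l$. By \eqref{eq:sep} this includes $\cW(T/R)$. Green's formula with $W_n$ gives
\[
\langle G,W_n\rangle=\int_{t=0}\psi\,W_n\,dy\,dx
\]
up to a negligible error. At $t=0$ only outgoing phases occur in $\psi$, and their amplitudes are the constants $\beta_0\ell_l$ near $x=0$. Repeated integration by parts in $x$ shows that the integral is $O(|\beta_0/n|)$, up to a negligible error.
\end{proof}

\subsection{One stage of the cascade}\label{s:stage}

Fix a large index $j_1$, at which the cascade will be started. For $j\le j_1$, we say that $(b,h,w)$ has property $(H_j)$ when the following holds.
\begin{itemize}
\item We have $b=\sum_{j\le j'<j_1}b_{j'}$. The source $h$ is supported in $\{x\le C_0t\le C_0t_{j_1}\}$, and $\|h\|_{H^{s+1}_\gamma}\le N_{j_1}^{-1}$.
\item The function $w$ is a solution of \eqref{eq:pert}, with $\|w\|_{H^s_\gamma}\le\delta_1$ and $\|w\|_0=\rho_j$.
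\item For $j\le j'<j_1$,
\begin{equation}\label{eq:two}
\|\mathbf 1_{t\le t_{j'}}w\|_0\le\rho_{j'},\qquad\|w\|_{H^2(\Omega_{t_{j'}})}\ge\rho_{j'}/N_{j'} .
\end{equation}
\item There is $F$, supported in the windows of stage $j$ and with Fourier modes $|n|\sim N_j$ only, such that
\begin{equation}\label{eq:struct}
\|F\|_0\le N_j^{-1+14\eps}\rho_j,\qquad\|w-\cR_\varphi F\|_0\le N_j^{-1/5}\rho_j .
\end{equation}
\end{itemize}

\begin{proposition}\label{p:stage}
Let $j_0\le j<j_1$, and let $(b,h,w^0)$ have property $(H_{j+1})$. Then there are a stage $b_j$ and a function $w$ such that $(b+b_j,h,w)$ has property $(H_j)$.
\end{proposition}

\begin{proof}
We shall choose integers $n_0,\dots,n_{m_*+3}$ and take $k_m:=n_{m+1}-n_m$. Set
\[
\varkappa:=\kappa+1/\sv_1>0,\qquad\nu_m:=\varkappa^{-1}\big(n_m(\xi_1-\xi_3)-n_{m+1}(\xi_2-\xi_3)\big),
\]
so that $n_m\phi_1+k_m\phi_3-n_{m+1}\phi_2=\varkappa\nu_mx$. Let $\varsigma_m(t):=T_m^{-1}\varsigma(t/T_m)$, where $\varsigma\in C_c^\infty((1,2))$ is nonnegative with integral $1$.

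\emph{Step 1: catching the perturbation.} Let $\rho:=\rho_{j+1}$ and write $w^0=\cR_\varphi F+w'$ as in $(H_{j+1})$. The amplitudes $a_n$ of \eqref{eq:Rphi} are nonzero for $O(\Nb)$ values of $n$ only. In the weighted $L^2$ norms,
\[
\sum\|a_n\|^2\gtrsim\rho^2,\qquad\sum\|a'_n\|^2\lesssim\Nb^{28\eps}\rho^2,\qquad\sum\|w'_n\|^2\le\Nb^{-2/5}\rho^2,
\]
where $w_n'$ is the $n$th Fourier mode of $w'$. Hence there is $n_0$, with $|n_0|\sim\Nb$, such that $a:=a_{n_0}$ satisfies
\begin{equation}\label{eq:n0}
\|a\|\gtrsim\Nb^{-1/2}\rho+\Nb^{-14\eps}\|a'\|+\Nb^{1/5}\|w'_{n_0}\| .
\end{equation}

The function $a$ vanishes for $t\le0$, and by \eqref{eq:sep} it is constant for $t\ge T_0/2$. Let $X(t):=\int_t^\infty\varsigma_0$. Then
\[
\|aX\|_{L^2}\ge(\log N)^{-C}\|a\|,\qquad\|(aX)'\|_{L^2}\le N^{15\eps}\|aX\|_{L^2}.
\]
As $n_1$ runs over $\mathbb Z$, the functions $e^{i\nu_0t}$ form an orthogonal basis on an interval of fixed length containing $\supp(aX)$. By Parseval's identity, we can choose $n_1$ such that
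\begin{equation}\label{eq:n1}
|\nu_0|\le2N^{15\eps},\qquad\Big|\int aXe^{-i\nu_0t}\,dt\Big|\ge N^{-8\eps}\|a\| .
\end{equation}
In particular $n_1=qn_0+O(N^{15\eps})$. We take $S_0(t):=\varsigma_0(t)e^{-i\nu_0t}$.

Only the mode $n_0$ of $w^0$ contributes to $\langle\Psi_{n_1},\cV_0^+w^0\rangle$. After transposition of $\cV_0^+$, the contribution of $w'$ is $O(\sa_0|n_0|N^{-1/6}\|a\|)$. That of $\cR_\varphi F$ is computed from \eqref{eq:Vlin}. By Assumption \ref{a:3} ii), the pairs of phases other than $(\phi_1,\phi_2)$ give integrals that oscillate in $x$ at frequency $\gtrsim|n_0|$. These integrals and the lower order terms contribute $O(\sa_0N^{16\eps}\|a\|)$. Since $\Theta=1$ where $t-x/\sv_1\ge0$, the main term is
\[
-i\sa_0n_0\mathsf J\iint a(t-x/\sv_1)\,S_0(t+\kappa x)\,e^{i\varkappa\nu_0x}\,dx\,dt=-\frac{i\sa_0n_0\mathsf J}\varkappa\int aXe^{-i\nu_0t}\,dt .
\]
The insertion of $\Pi$ is again negligible. From \eqref{eq:n0} and \eqref{eq:n1} we obtain
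\begin{equation}\label{eq:catch}
|\langle\Psi_{n_1},\cV_0^+\Pi w^0\rangle|\ge N^{-4}\rho_{j+1}.
\end{equation}

\emph{Step 2: conversion and amplification.} Take $n_2:=\lceil N\rceil$ and $S_1:=\varsigma_1$. For $m\ge2$, let $n_{m+1}$ be an integer nearest to $qn_m$, so that $\nu_m=O(1)$, and take
\[
S_m:=-(\varsigma_m'+i\nu_m\varsigma_m).
\]
Define $Y_0:=\Pi w^0$ and $Y_{m+1}:=\cT_m^+Y_m$. We claim that
\begin{equation}\label{eq:lower}
\|Y_{m_*+2}\|_0\ge N^{m_*\eps-8}\rho_{j+1}\ge N\rho_j .
\end{equation}
The second inequality holds because $m_*\eps\ge3s\eps^2$, $\rho_{j+1}\ge N^{-2s\eps^2}\rho_j$ and $s\eps^2\ge9$.

Let $I:=\langle\Psi_{n_{m_*+3}},\cV^+_{m_*+2}Y_{m_*+2}\rangle$, so that $|I|\le\|Y_{m_*+2}\|_0$. We show by descending induction, from $m=m_*+2$ to $m=1$, that up to a negligible error
\begin{equation}\label{eq:ind}
I=\mathfrak m\,\langle\psi,\cV_m^+Y_m\rangle,\qquad|\mathfrak m|\sim N^{(m_*+2-m)\eps},\qquad\psi=\Psi_{n_{m+1}}+\sum_l\Ot(N^{-1})e^{-in_{m+1}\phi_l}.
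\end{equation}

Assume this for some $m\ge2$, and let $G$ be the image of $\psi$ under the transpose of $\cV_m^+$. Its normal frequencies $n_{m+1}\xi_{l'}-k_m\xi_3$ differ from $n_m\xi_l$ by
\[
n_m\big(q(\xi_{l'}-\xi_3)-(\xi_l-\xi_3)\big)+O(1).
\]
We move the bounded differences into the amplitudes. Lemma \ref{l:wkb} a) then applies to $G/(\sa_mn_m)$, with $n=n_m$ and $F=\cV^+_{m-1}Y_{m-1}$. At leading order, the only resonance with an incoming phase is $(l,l')=(1,2)$. For $t\ge0$ we find
\[
\mathfrak g(t)=-i\mathsf J\int_0^\infty S_m(t+\varkappa x)e^{i\varkappa\nu_mx}\,dx+\Ot(N^{-1})=-\frac{i\mathsf J}\varkappa\,\varsigma_m(t)+\Ot(N^{-1}).
\]
Hence $\beta=n_m\mathsf J/\varkappa+\Ot(1)$ on $[0,T_m]$. By \eqref{eq:sep}, this gives \eqref{eq:ind} for $m-1$, with $\mathfrak m$ multiplied by $\sa_mn_m^2\mathsf J/\varkappa$, whose modulus is $\sim N^\eps$.

For $m=1$, the normal frequencies of $G$ are $n_1\xi_*+n_2(\xi_{l'}-\xi_*)$. They are at distance $\sim|n_1|$ from $n_1\xi_l$ when $\xi_l\ne\xi_*$, in particular for $l\in\In$. When $\xi_l=\xi_*$, the distance is $0$ or $\gtrsim N$. So Lemma \ref{l:wkb} b) applies to $G/(\sa_1n_1)$. Formula \eqref{eq:Vlin} and integration by parts in $x$ give
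\[
\langle G,W_{n_1}\rangle=\langle\psi,\cV_1^+W_{n_1}\rangle=\sa_1\big(Q(n_2/n_1)+\Ot(N^{-1})\big),
\]
where $Q$ comes from the boundary terms. Since $|Q(n_2/n_1)|\gtrsim N^{-d_0\eps^2}\ge N^{-1/2}$, we conclude that, up to a negligible error,
\[
|I|\gtrsim N^{(m_*+1)\eps}N^{-7/2}\,|\langle\Psi_{n_1},\cV_0^+\Pi w^0\rangle| .
\]
Together with \eqref{eq:catch}, this proves \eqref{eq:lower}.

\emph{Step 3: the exact solution reaches the size $\rho_j$.} The stage $b_j$ now depends only on $\mu=(\mu_0,\dots,\mu_{m_*+1})$, in the closed unit polydisc. Let $\mathcal U$ be the set of $\mu$ for which \eqref{eq:pert}, with background $b+b_j$, has a solution satisfying
\[
\|w\|_{H^s_\gamma}\le\delta_1,\qquad\|w\|_0\le\rho_j .
\]
It contains $0$, and it is closed by Proposition \ref{p:smooth} iii). All these solutions coincide with $w^0$ for $t\le t_{j+1}$. By Proposition \ref{p:high}, they satisfy $\|w\|_{H^s_\gamma}\le\delta_1/2$.

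Suppose that $\|w\|_0<\rho_j$ everywhere on $\mathcal U$. Then $\mathcal U$ is also open, by Proposition \ref{p:smooth} ii), so it is the whole polydisc. We derive a contradiction. From \eqref{eq:duhamel},
\begin{equation}\label{eq:diff}
w=w^0+\sum_{m=0}^{m_*+1}\cR\cV_mw+\cR\big(\mathcal Q(b+b_j,w)-\mathcal Q(b,w^0)\big).
\end{equation}
The last source vanishes for $t\le t_{j+1}$. By interpolation it is $O(N^{15}\rho_j^2)$ in $\|\cdot\|_2$.

Let $w_{-1}:=w^0$ and $w_m:=w_{m-1}+\cR\cV_mw$. By causality, $w=w_m$ on $\cW(T_m)$, up to the last term of \eqref{eq:diff}. By \eqref{eq:bbound} and \eqref{eq:interp}, $\|\cV_mw\|_{s-1}\lesssim1$. Hence $\|w_m\|_{s-2}\lesssim1$, and $\|(1-\Pi)w_m\|_1\lesssim N^{4-s\eps}\rho_j$. It follows that
\[
(1-\cT_m)\Pi w_m=\Pi w_{m-1}+O(N^{5-s\eps}\rho_j).
\]
By \eqref{eq:norms} and Lemma \ref{l:nil}, the product of the norms of the operators $(1-\cT_m)^{-1}$ is at most $N^{49s\eps^2}$. Since $49s\eps^2+5<s\eps$, we get
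\begin{equation}\label{eq:prod}
\big\|(1-\cT_{m_*+1})^{-1}\cdots(1-\cT_0)^{-1}\Pi w^0\big\|_0\le2\rho_j\qquad\text{for every }\mu .
\end{equation}

In the Neumann series of $(1-\cT_m)^{-1}$, every three further terms gain a factor $N^{-1/5}$. In the Taylor expansion of $\cT_m$ in $(\mu_m,\bar\mu_m)$, every further order gains a factor $N^{-1}$. So, up to an error $\rho_j$, the function inside the norm in \eqref{eq:prod} is a polynomial in $(\mu,\bar\mu)$, of a degree that does not depend on $j$. This polynomial is bounded by $3\rho_j$ on the polydisc, so its coefficients are $O(\rho_j)$. The coefficient of $\mu_0\mu_1\cdots\mu_{m_*+1}$ is $Y_{m_*+2}$. This contradicts \eqref{eq:lower} when $j_0$ is large.

We can therefore fix $\mu\in\mathcal U$ with $\|w\|_0=\rho_j$.

\emph{Step 4: structure of the new solution.} We have $\|w^0\|_0\le N^{-9}\rho_j$. So \eqref{eq:diff}, which holds throughout $\mathcal U$, gives
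\[
\rho_j\lesssim\|\cV[b_j]w\|_1\lesssim N^{2/3}\|w\|_{H^2(\Omega_{t_j})}.
\]
This proves \eqref{eq:two} for $j'=j$. For $j'>j$ it is inherited from $w^0$.

Let $\cT:=\sum_{m=2}^{m_*+1}\cT_m$. By \eqref{eq:norms} and \eqref{eq:diff}, $w=\cT w+O(N^{-1}\rho_j)$. Hence $w=\cT^2w+O(N^{-1/2}\rho_j)$. Lemma \ref{l:nil} now gives
\[
w=\Pi\cR_\varphi F+O(N^{-1/4+16\eps}\rho_j),\qquad F:=\sum_{m=2}^{m_*+1}\mathsf E_m\cV_m\mathsf D_m\cT w .
\]
The function $F$ is supported in the windows of stage $j$. It has modes $|n|\sim N$ only, with constants that depend on $q$ and $m_*$ and not on $j$. Moreover $\|F\|_0\lesssim N^{-1+13\eps}\rho_j$. Finally $\|(1-\Pi)\cR_\varphi F\|_0\lesssim\|F\|_0$ by Lemma \ref{l:R}, because $|\sigma|\gtrsim|n|$ at these frequencies. This proves \eqref{eq:struct}.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

We may increase $s$ as required in Section \ref{s:back}.

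\emph{Starting the cascade.} Let $N=N_{j_1}$, $n=\lceil N\rceil$ and $b=0$. Take
\[
h=\mu\,\varrho(t,x)\cos(n\phi_2)\,{}^t\ell_2,\qquad0\le\mu\le N^{-1+\eps}\rho_{j_1},
\]
where $\varrho=\Ot(1)$ has integral $1$ and is supported in $\cW(T_0)\cap\{x\le C_0t\}$. Then $\|h\|_{H^{s+1}_\gamma}\le N^{-1}$. Since $\ell_2\neq0$, formula \eqref{eq:Rphi} gives $\|\cR_\varphi h\|_0\gtrsim N\mu$.

As long as a solution exists with $\|w\|_{H^s_\gamma}\le\delta_1$ and $\|w\|_0\le\rho_{j_1}$, equation \eqref{eq:duhamel} and Lemma \ref{l:R} give
\[
\|w-\cR_\varphi h\|_0\lesssim N^{-1/2+2\eps}\rho_{j_1}.
\]
Here we used that the spectrum of $h$ is concentrated at distance $\gtrsim N$ from the other critical lines. These bounds are incompatible for the largest value of $\mu$. By the continuity argument of Step 3, there is $\mu$ with $\|w\|_0=\rho_{j_1}$. So $(H_{j_1})$ holds, with $F=h$.

\emph{Passing to the limit.} Proposition \ref{p:stage} now provides, for each $j_1>j_0$, a triple $(b^{j_1},h^{j_1},w^{j_1})$ with property $(H_{j_0})$. For fixed $j$, the integers $n_m$ range over a finite set and $\mu$ ranges over a compact set. After a diagonal extraction, every stage converges in $C^\infty$ as $j_1\to\infty$. By \eqref{eq:bbound}, $b^{j_1}$ then converges in $C^r$ to an infinite sum of stages $b=\sum_{j\ge j_0}b_j$.

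The stages have disjoint supports. Hence $b$, $f:=L(b,\partial)b$ and $g:=Bb_{|x=0}$ are smooth for $t>0$, and their $C^r$ norms are $O(\sum_{j\ge j_0}N_j^{-c})$.

Let $T:=1/C_0$. The functions $w^{j_1}$ are supported in $\{x\le C_0t\}$, so the cutoff $\chi$ plays no role for $t\le T$. They are bounded in $H^s(\Omega_T)$. A subsequence converges in $H^{s-1}(\Omega_T)$ to some $w\in H^s(\Omega_T)$ of norm $O(\delta_1)$. Since $h^{j_1}\to0$, both
\[
u:=b\qquad\text{and}\qquad\tilde u:=b+w
\]
solve \eqref{eq:main}. The lower bound in \eqref{eq:two} passes to the limit, so $w$ does not vanish identically on any $\Omega_{t_j}$. Taking $\delta_1$ small and $j_0$ large gives the required smallness. \qed

\section{The example of gas dynamics}\label{s:gas}

Let $M\in(0,1)$ be the Mach number. In this section $\tau$ stands for the complex frequency $\tau-i\gamma$. We set
\[
\mathfrak r:=\big(\tau^2-(1-M^2)\eta^2\big)^{1/2},
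\]
with negative imaginary part for $\gamma>0$, extended by continuity. The hyperbolic region is the set where $\mathfrak r$ is real and nonzero, and there $\mathfrak r$ has the sign of $\tau$. The Euler equations satisfy the hyperbolicity requirement of Assumption \ref{a:1}, and the boundary is noncharacteristic in both examples below.

\subsection{Subsonic outflow: non-uniqueness without source terms}

Consider an ideal gas with adiabatic exponent $\gamma_a>1$, pressure $p$, velocity $\mathbf u=(u_x,u_y)$ and normalized entropy $\mathsf s$:
\begin{equation}\label{eq:euler}
\begin{cases}
(\partial_t+\mathbf u\cdot\nabla)p+\gamma_a\,p\dive\mathbf u=0,\\
(\partial_t+\mathbf u\cdot\nabla)\mathbf u+e^{\mathsf s}(p/p_0)^{-1/\gamma_a}\nabla p=0,\\
(\partial_t+\mathbf u\cdot\nabla)\mathsf s=0 .
\end{cases}
\end{equation}
We take $p_0=1/\gamma_a$, so that the sound speed is $1$ at the reference state $(p_0,-M,0,0)$. The gas leaves through $x=0$, where we impose the impedance condition
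\begin{equation}\label{eq:imp}
u_x+M=\beta\,(p-p_0),\qquad M<\beta<1 .
\end{equation}
Let $\mathfrak q:=(\beta-M)/(1-\beta M)\in(0,1)$. The condition on $\mathfrak q$ below excludes one value of $\beta$.

\begin{theorem}\label{th:outflow}
Assume that $\mathfrak q^2\ne1/(2-M^2)$, and let $r\in(1,2)$. There are $T>0$ and a compactly supported function $\mathsf s_0\in C^r(\T\times\R_+)$, arbitrarily small and smooth for $x>0$, such that \eqref{eq:euler}, \eqref{eq:imp} has two solutions in $C^r([0,T]\times\T\times\R_+)$ with the initial data
\[
p=p_0,\qquad\mathbf u=(-M,0),\qquad\mathsf s=\mathsf s_0 .
\]
In the first, $p$ and $\mathbf u$ are constant and $\mathsf s=\mathsf s_0(y,x+Mt)$. In the second, the pressure is not constant on any time interval $[0,T']$ with $T'>0$.
\end{theorem}

\begin{proof}
Let $\omega:=\tau-M\xi$. The acoustic modes satisfy $\omega^2=\xi^2+\eta^2$, with eigenvector $(\omega,-\xi,-\eta,0)$ in the variables $(p,u_x,u_y,\mathsf s)$. The roots are
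\[
\xi_{1,2}=\frac{-M\tau\mp\mathfrak r}{1-M^2},\qquad\omega_{1,2}=\frac{\tau\pm M\mathfrak r}{1-M^2},\qquad\xi_3=\frac\tau M .
\]
Only $\xi_1$ is incoming. The double root $\xi_3$ carries vorticity and entropy. On the acoustic eigenvectors, $B$ takes the values
\[
-(\xi_{1,2}+\beta\omega_{1,2})=-\frac{1-\beta M}{1-M^2}\,(\mathfrak q\tau\mp\mathfrak r).
\]
So $\Delta$ vanishes exactly when $\mathfrak r=\mathfrak q\tau$, that is, on the two hyperbolic lines
\[
\tau=\pm c\eta,\qquad c^2=\frac{1-M^2}{1-\mathfrak q^2}.
\]
There $\partial_\tau(\mathfrak q\tau-\mathfrak r)=\mathfrak q-1/\mathfrak q\ne0$. Hence Assumption \ref{a:2} holds.

The direction $\varphi=(c,1)$ has three lifts, and
\[
q=\frac{\omega_1}{\omega_2}=\frac{1+M\mathfrak q}{1-M\mathfrak q}>1 .
\]
By Remark \ref{r:three}, it remains to check that $\mathsf J\neq0$. We take $r_3=(0,0,0,1)$.

The row $\theta$ is a nonzero multiple of $B$, which does not vanish on the outgoing acoustic eigenvector. The linearized system is symmetric, so $\ell_2$ is a nonzero multiple of $(\omega_2,-\xi_2,-1,0)$. Up to a nonzero factor, $e_1=(\omega_1,-\xi_1,-1,0)$, and then $L_1(r_3,\alpha_1)e_1=\omega_1(0,\xi_1,1,0)$. The vector $L_1(e_1,\alpha_3)r_3$ is parallel to $r_3$, so $\ell_2$ annihilates it. Thus $\mathsf J$ is a nonzero multiple of
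\[
\xi_1\xi_2+1=\frac{2-M^2-c^2}{1-M^2},
\]
which vanishes only if $\mathfrak q^2=1/(2-M^2)$.

We now carry out the construction with $\kappa=1/M$. As $\alpha_3$ is outgoing, $\xi_*=\xi_3$. Both $t+\kappa x$ and $\phi_3=y+c(x+Mt)/M$ are functions of $(y,x+Mt)$. If we omit the factor $\Theta$ in every term \eqref{eq:b} of the limit background $b$, we therefore obtain a function
\[
\tilde b=\mathsf s_0(y,x+Mt)\,r_3 .
\]
The function $\mathsf s_0$ has the stated properties, by the bounds that gave \eqref{eq:bbound}. Added to the reference state, $\tilde b$ is an exact solution of \eqref{eq:euler}, \eqref{eq:imp}.

In $\{x<3C_0t/2\}$ we have $\tilde b=b$, so $f=0$ there and $g=0$. In $\{x\ge C_0t\}$ we have $w=0$. Hence $\tilde b+w$ is a second exact solution with the same initial data.

Suppose that its pressure were constant on $[0,T']$. Then $\mathbf u$ and $\mathsf s$ would be constant along particle paths. All these paths come from $t=0$, because the flow is outgoing. This would give $w=0$ on $\Omega_{T'}$, which is false.
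\end{proof}

\subsection{Subsonic inflow}

We end with the example of \cite[Section 5]{Kil22}. The unknowns are the specific volume $v$ and the velocity $\mathbf u$ of an isentropic gas with sound speed $\mathsf c(v)$. The operator $L$ is given by
\[
(\partial_t+\mathbf u\cdot\nabla)v-v\dive\mathbf u,\qquad(\partial_t+\mathbf u\cdot\nabla)\mathbf u-\frac{\mathsf c(v)^2}v\nabla v .
\]
We normalize the reference state to $(v,u_x,u_y)=(1,M,0)$ with $\mathsf c(1)=1$. The boundary condition prescribes the tangential velocity and the quantity $Mv+u_x$.

\begin{theorem}\label{th:inflow}
For every $M\in(0,1)$ and every smooth pressure law with $\mathsf c>0$, this problem satisfies Assumptions \ref{a:1}, \ref{a:2} and \ref{a:3}. Theorems \ref{th:main} and \ref{th:uniq} therefore apply to it.
\end{theorem}

\begin{proof}
Now $\omega:=\tau+M\xi$, and the acoustic eigenvectors are $(\omega,\xi,\eta)$. The roots are
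\[
\xi_{1,2}=\frac{M\tau\mp\mathfrak r}{1-M^2},\qquad\xi_3=-\frac\tau M,
\]
and only $\xi_2$ is outgoing. The linearized system is symmetric, so $E_-$ is the kernel of the row $(\omega_2,\xi_2,\eta)A_2$. The kernel of $B$ is spanned by $e=(1,-M,0)$, and $A_2e=(2M,-1-M^2,0)$. Thus $\Delta$ is, up to a nonvanishing factor,
\[
2M\omega_2-(1+M^2)\xi_2=M\tau-\mathfrak r .
\]
It vanishes exactly on the hyperbolic lines $\tau=\pm\eta$, where its $\tau$ derivative is $M-1/M\ne0$.

At $\varphi=(1,1)$ we have
\[
\xi_1=0,\qquad\xi_2=\frac{2M}{1-M^2},\qquad\xi_3=-\frac1M,\qquad q=\frac{1-M^2}{1+M^2}\in(0,1).
\]
Here $e_1=(1,0,1)$, we take $r_3=(0,M,1)$, and $\ell_2$ is a nonzero multiple of $(1+M^2,2M,1-M^2)$. The shear wave $r_3$ has no volume component and no divergence. So only the convective terms contribute to the interaction:
\[
L_1(r_3,\alpha_1)e_1=e_1,\qquad L_1(e_1,\alpha_3)r_3=r_3 .
\]
Hence $\mathsf J$ is a nonzero multiple of
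\[
2+(q-1)(1+M^2)=2(1-M^2)\ne0 .
\]
Remark \ref{r:three} concludes the proof.
\end{proof}

In both examples, the two solutions also solve the three-dimensional problem, with a zero third velocity component and no dependence on the third coordinate. Non-uniqueness thus holds in space dimension three as well, which is the setting of \cite{Kil22}.

\end{document}
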